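\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
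\newcommand{\cY}{\mathcal{Y}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sO}{\mathsf{O}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\vac}{\mathbf{1}}
\newcommand{\tens}{\boxtimes}
\newcommand{\til}{\widetilde}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Sym}{Sym}

\title[Kazhdan-Lusztig correspondence for $W$-algebras]{A Kazhdan-Lusztig correspondence for principal $W$-algebras at negative rational levels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 17B69, 17B37, 17B67, 18M15}

\begin{document}

\begin{abstract}
Let $\fg$ be a simply-laced simple Lie algebra of any rank with Coxeter number $h$, and let $k+h=-p/q$ with $\max(p,q)\geq h$. We determine the braided tensor category of finite-length modules for the principal $W$-algebra $W^k(\fg)$ whose composition factors lie in the Kac table, including all logarithmic modules. It is the category of finite-dimensional comodules for an explicit Hopf algebra, obtained by blowing up the product of the quantum groups at $e^{\pi iq/p}$ and $e^{\pi ip/q}$ along the diagonal of their quantum Frobenius maps. The proof uses the affine Kazhdan-Lusztig equivalence at $k$ and at its Feigin-Frenkel dual; this is known for all such levels in type $A$, and for large $p$ and $q$ in types $D$ and $E$. As consequences, the category is rigid with trivial M\"uger center, both Drinfeld-Sokolov reductions are fully faithful braided tensor functors, and the simple modules satisfy a Steinberg tensor product theorem.
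\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The theorem of Kazhdan and Lusztig \cite{KL} identifies a category $KL^k(\fg)$ of modules for an affine Lie algebra with the representation category of a quantum group. It is deepest at negative rational shifted levels, where the quantum parameter is a root of unity and neither category is semisimple. This paper proves the corresponding theorem for the principal $W$-algebra $W^k(\fg)$, for $\fg$ simply laced.

Here two quantum groups are involved. Feigin-Frenkel duality \cite{FF} identifies $W^k(\fg)$ with $W^{\check k}(\fg)$, where $(k+h)(\check k+h)=1$, so Drinfeld-Sokolov reduction gives functors to $W^k(\fg)$-modules from both $KL^k(\fg)$ and $KL^{\check k}(\fg)$. At irrational levels the result is now understood, through the work of Creutzig, Dhillon, and Nakatsuka \cite{CDN} and of Arakawa and Li \cite{AL} on a conjecture of Aganagic, Frenkel, and Okounkov \cite{AFO}. The modules with composition factors in the Kac table then form a semisimple category, which is the Deligne product of the two Kazhdan-Lusztig categories up to a bicharacter in the braiding.

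At rational levels, earlier work on the tensor structure for universal $W$-algebras concerns the Virasoro algebra. Its tensor categories were constructed in \cite{CJORY} and studied further in \cite{GN,MS,Mc}. McRae and Yang \cite{MY} obtained tensor functors into them from the Kazhdan-Lusztig categories of $\mathfrak{sl}_2$ at two dual admissible levels (see also \cite{Xu}), and asked about higher rank. However, a pair of functors does not determine the target category. At rational levels the two images overlap, and we will see that they do not generate it. We know of no earlier description of this category at a rational level in rank greater than one.

\subsection{Main results}

Let $G$ be the simply connected group of $\fg$, let $P\supseteq Q$ be the weight and root lattices, $P_+$ the dominant weights, and $\rho$ the Weyl vector. Roots have square length $2$. Fix
\[
\kappa_0=k+h=-p/q,\qquad p,q\in\ZZ_{\geq1}\ \text{relatively prime}.
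\]
For $\lambda,\mu\in P_+$, let $\bL_{\lambda,\mu}$ be the simple $W^k(\fg)$-module whose highest weight is the Weyl group orbit of $\lambda+\rho-\kappa_0(\mu+\rho)$. These modules form the \emph{Kac table}. Let $\cO^k$ be the category of finite-length grading-restricted generalized $W^k(\fg)$-modules with all composition factors in the Kac table. The operator $L(0)$ need not be semisimple on them.

To define the other side, we let the level vary. Put
\[
R=\CC[[t]],\qquad \kappa=\kappa_0+t,\qquad v=e^{-\pi i/\kappa},\qquad \check v=e^{-\pi i\kappa}.
\]
Modulo $t$, the last two become $\zeta=e^{\pi iq/p}$ and $\check\zeta=e^{\pi ip/q}$. Let $\sO_v$ and $\sO_{\check v}$ be the quantum function algebras of $G$ over $R$. Let $\sA$ be their tensor product, with the sign rule of Section \ref{subsec:glue}. Quantum Frobenius embeds a single Hopf algebra $\sO_\eta$, where $\eta=(-1)^{pq}$, into both $\sO_\zeta$ and $\sO_{\check\zeta}$. Let $I\subseteq\sA$ be the ideal generated by $t$ and lifts of the differences $\Fr_1(f)-\Fr_2(f)$, $f\in\sO_\eta$. We set
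\[
\til\sA=\sum_{n\geq0}t^{-n}I^n\subseteq\sA[t^{-1}],\qquad \sD=\til\sA/t\til\sA .
\]
We will show that $\sD$ is a coquasitriangular Hopf algebra over $\CC$. We call it the \emph{modular double}, after \cite{Fa}. We write $\Rep$ for the category of comodules that are finite over the ground ring.

We use the affine Kazhdan-Lusztig theorem in the following form.
\begin{itemize}
\item[(KL)] There are braided tensor equivalences $KL^k(\fg)\cong\Rep\sO_\zeta$ and $KL^{\check k}(\fg)\cong\Rep\sO_{\check\zeta}$ which match Weyl modules of the same highest weight.
\end{itemize}
By \cite{KL}, this holds for all $p,q$ in type $A$. In types $D$ and $E$, it holds when $p$ and $q$ exceed a bound depending only on $\fg$. For the agreement of the tensor structure of \cite{KL} with the vertex algebraic one, see \cite{Zh}.

\begin{thm}\label{thm:main}
Assume $\max(p,q)\geq h$ and \textup{(KL)}. Then $\cO^k$ is closed under the fusion product of $C_1$-cofinite modules, and there is an equivalence of braided tensor categories
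\[
\Psi:\Rep\sD\xrightarrow{\ \sim\ }\cO^k .
\]
Its restrictions to $\Rep\sO_\zeta$ and $\Rep\sO_{\check\zeta}$ are the two Drinfeld-Sokolov reductions.
\end{thm}

In particular, for each $n$ the theorem applies unconditionally to $W^k(\mathfrak{sl}_n)$ at all but finitely many negative rational shifted levels. The Hopf algebra $\sD$ contains the glued quantum group $\sE=\sA/I$, and it has a filtration whose associated graded is a smash product of $\Sym(\fg^*)$ with $\sE$ (Corollary \ref{cor:gr}). The factor $\Sym(\fg^*)$ accounts for modules that are not subquotients of fusion products of the two reductions. This is visible in part (4) below.

\begin{cor}\label{cor:main}
Under the hypotheses of Theorem \ref{thm:main}:
\begin{enumerate}
\item $\cO^k$ is rigid and has trivial M\"uger center.
\item Both Drinfeld-Sokolov reductions are fully faithful braided tensor functors.
\item Every simple object is $\bL_{\lambda,\mu}$ for a unique pair with $\mu$ $q$-restricted, and for such a pair $\bL_{\lambda,\mu}\cong\bL_{\lambda,0}\tens\bL_{0,\mu}$. The Grothendieck ring embeds in $\ZZ[P]$ by sending this module to the product of the characters of the simple quantum group modules $L(\lambda)$ and $\check L(\mu)$, with weights multiplied by $q$ and $p$ respectively.
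\item Put $\mathbf S_\nu=\bL_{(p-1)\rho+p\nu,(q-1)\rho}$, and let $V_\nu$ be the simple $G$-module of highest weight $\nu$. Then for all $j\geq0$,
\[
\Ext^j_{\cO^k}(\mathbf S_\nu,\mathbf S_{\nu'})\cong\Hom_G(V_\nu,\Lambda^j\fg\otimes V_{\nu'}).
\]
\end{enumerate}
\end{cor}

Feigin-Frenkel duality exchanges $p$ and $q$, and the definition of $\sD$ is symmetric under $\kappa\mapsto1/\kappa$. We will therefore assume $q\geq h$ in Section \ref{sec:proof}.

\subsection{Methods and related work}

We first construct both reductions as tensor functors over $R$. Their Frobenius parts become isomorphic modulo $t$, and we show that this forces an extension of the two functors to the blow-up. The key computation is that the first-order terms of the two $R$-matrices cancel along the Frobenius diagonal (Proposition \ref{prop:coiso}). We then show that the resulting braiding is so nondegenerate that $\Rep\sD$ cannot be enlarged. Thus we never compute an extension group of $W$-modules directly, apart from the self-extensions of the vacuum.

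Several ingredients are adapted from elsewhere. The commutative model for $\sD$ is the N\'eron blow-up of a group scheme and of its torsors \cite{WW,MRR}. Gluing along quantum Frobenius uses the methods of \cite{AG,Ne2}, and a quotient of a product of two quantum $\mathfrak{sl}_2$'s appears in \cite{FGST}. The maximality argument is suggested by M\"uger's factorization theorem \cite{Mu}. The fiber functor in Section \ref{subsec:lift} is that of Kazhdan and Lusztig \cite{KL}; see also \cite{NT}. The lax tensor structure on reduction, and the use of Whittaker coinvariants to study $C_1$-quotients, appear at irrational levels in \cite{AL}.

\subsection{Open problems}

We do not treat positive levels, non-simply-laced algebras, or the finitely many levels with $p,q<h$. The last restriction enters only through Arakawa's irreducibility theorem, stated as (D4) below. We also do not prove that $\cO^k$ contains every $C_1$-cofinite module; at irrational levels the analogous statement is a conjecture of \cite{AL}. At positive levels, the results of \cite{MY} suggest looking for a tensor functor to a category of this kind, rather than an equivalence.

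\subsection{Outline}

Section \ref{sec:double} constructs $\sD$. Section \ref{sec:functors} gives criteria for a tensor functor out of $\Rep\sD$ to exist and to be an equivalence. Section \ref{sec:deform} lifts (KL) to $R$, and Section \ref{sec:DS} studies the two reductions over $R$. Section \ref{sec:proof} verifies the criteria for $\cO^k$.

\section{The modular double at a root of unity}\label{sec:double}

In this section we glue the two quantum groups and show that the braiding survives the blow-up. A subscript $0$ denotes reduction modulo $t$, and \emph{flat} means $R$-torsion-free. Comodules are left comodules unless we say otherwise.

\subsection{Quantum groups and quantum Frobenius}

Let $U_v$ be Lusztig's divided power quantum group over $R$, with
\[
\Delta E_i=E_i\otimes1+K_i\otimes E_i,\qquad \Delta F_i=F_i\otimes K_i^{-1}+1\otimes F_i.
\]
We normalize $\sO_v$ so that $\Rep\sO_v$ is the category of $R$-finite integrable $U_v$-modules. Put $\phi(\lambda,\lambda')=e^{\pi i(\lambda,\lambda')/\kappa}$, and write $\phi(x,y)$ for its value on the weights of vectors $x,y$. The braiding is $c(x\otimes y)=\phi(x,y)\,\Theta(y\otimes x)$, where
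\begin{equation}\label{eq:theta}
\Theta=\prod_{\alpha>0}\ \sum_{n\geq0}\vartheta_n(v)\,F_\alpha^{(n)}\otimes E_\alpha^{(n)},\qquad
\vartheta_n(v)=(-v)^n\prod_{j=1}^n(1-v^{-2j})
\end{equation}
is an ordered product \cite[Chapters 7, 8]{Ja}. The $t$-adic valuation of $\vartheta_n(v)$ is $\lfloor n/p\rfloor$. The same conventions apply to $\check v$, with $\kappa$ replaced by $1/\kappa$ and $p$ by $q$.

A braiding on comodules is given by a form $r$, through $c(x\otimes y)=r(x_{(-1)},y_{(-1)})\,y_{(0)}\otimes x_{(0)}$. If $m$ is the product of the Hopf algebra, then
\begin{equation}\label{eq:comm}
m\circ c=m\circ\hat r,\qquad \hat r(a\otimes b)=a_{(1)}\otimes b_{(1)}\,r(a_{(2)},b_{(2)}).
\end{equation}

Let $L(\lambda)$ and $\check L(\mu)$ be the simple modules at $\zeta$ and $\check\zeta$. We use the following known facts, and their analogues for $\check\zeta$.
\begin{itemize}
\item[(Q1)] \cite[\S\S33.2, 35.1, 41.1]{Lu}, \cite{Ne2}. There is a Hopf embedding $\Fr_1:\sO_\eta\to\sO_\zeta$, where $\eta=\zeta^{p^2}=\check\zeta^{q^2}$. It multiplies weights by $p$. Its dual sends $E_\alpha^{(pn)}$ to $E_\alpha^{(n)}$ and kills the other divided powers, and similarly for $F_\alpha$. By \eqref{eq:theta}, $\Fr_1$ and $\Fr_2:\sO_\eta\to\sO_{\check\zeta}$ induce the same braiding on $\cF=\Rep\sO_\eta$, namely $e^{-\pi ipq(\nu,\nu')}$ times the flip on weights $\nu,\nu'$. The category $\cF$ is $\Rep G$ with associativity and braiding rescaled by an abelian $3$-cocycle on $P/Q$. Its part with weights in $Q$ is $\cF_{\mathrm{ad}}\cong\Rep G_{\mathrm{ad}}$.
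\item[(Q2)] \cite{AG,Ne1,Ne2}. The algebra $\sO_\zeta$ is faithfully flat over $\Fr_1(\sO_\eta)$. If $\lambda$ is $p$-restricted, then $L(\lambda+p\nu)\cong L(\lambda)\otimes L(p\nu)$, and $L(\lambda)$ is simple over the algebra generated by the $E_i,F_i,K_i$. The module $L((p-1)\rho)$ is projective.
\item[(Q3)] \cite{APW,RH}. Higher extensions of Weyl modules by dual Weyl modules vanish. Tensor products of Weyl modules have Weyl filtrations. The tensor product of a fixed finite-dimensional module with a sufficiently dominant dual Weyl module has a dual Weyl filtration.
\end{itemize}

\subsection{Gluing along Frobenius}\label{subsec:glue}

Let $\sA$ be the coalgebra $\sO_v\otimes\sO_{\check v}$, with the product for which the factors are subalgebras and
\[
ba=(-1)^{(\lambda,\mu)-(\lambda',\mu')}ab.
\]
Here $a\in\sO_v$ has left and right weights $\lambda,\lambda'$, and $b\in\sO_{\check v}$ has weights $\mu,\mu'$. This is a cocycle twist of the usual tensor product. It has a form $r$ extending those of the factors, with $r(a,b)=r(b,a)=\eps(a)\eps(b)e^{-\pi i(\lambda,\mu)}$. So the monodromy $c^2$ between comodules of the two factors is $e^{-2\pi i(\lambda,\mu)}$, which depends only on classes in $P/Q$. The Cartan part of $r$ is $e^{\pi i\langle\cdot,\cdot\rangle}$, where
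\[
\langle(\lambda,\mu),(\lambda',\mu')\rangle=\kappa^{-1}(\lambda-\kappa\mu,\lambda'-\kappa\mu').
\]
At $t=0$ this depends only on $\xi=q\lambda+p\mu$ and $\xi'=q\lambda'+p\mu'$.

Let $I_0\subseteq\sA_0$ be the right ideal generated by the elements $\Fr_1(f)-\Fr_2(f)$. Let $I\subseteq\sA$ be its preimage. Put $\sE=\sA_0/I_0$ and $\cE=\Rep\sE$.

\begin{lem}\label{lem:glue}
\begin{enumerate}
\item $I_0$ is a Hopf ideal contained in both radicals of $r$. Thus $\cE$ is braided.
\item There is a left coideal subalgebra $\sB=\bigoplus_\nu L(p\nu)\otimes\check L(q\nu)^*$ of $\sA_0$, with trivial right $\sE$-coaction, over which $\sA_0$ is faithfully flat. If $\fm=\sB\cap\ker\eps$, then $I_0=\fm\sA_0$. As an algebra of $\sE$-comodules, $\sB$ lies in $\cF_{\mathrm{ad}}$; it is $\CC[G]$ with the conjugation action, and $\fm$ is the ideal of the identity.
\item Restriction from $\sA_0$-comodules to $\sE$-comodules has an exact right adjoint, which sends the restriction of $X$ to $X\otimes\sB$.
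\item Let $\cC_0$ be an abelian braided category with right exact tensor product. Suppose that exact braided tensor functors $\Phi_1,\Phi_2$ from $\Rep\sO_\zeta$, $\Rep\sO_{\check\zeta}$ to $\cC_0$ have mutual monodromy $e^{-2\pi i(\lambda,\mu)}$, and that $\Phi_1\Fr_1\cong\Phi_2\Fr_2$ as tensor functors. Then they extend to an exact braided tensor functor $\Phi_\cE:\cE\to\cC_0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) At $t=0$, only exponents less than $p$ occur in \eqref{eq:theta}. Hence $r(\Fr_j(f),\cdot)$ and $r(\cdot,\Fr_j(f))$ are given by the Cartan part of $r$, and so do not depend on $j$. By \eqref{eq:comm}, for $f$ homogeneous, $\Fr_1(f)$ and $\Fr_2(f)$ commute with any homogeneous element up to the same scalar. So $I_0$ is two-sided. It is a Hopf ideal because the $\Fr_j$ are Hopf maps.

(2) Let $\sB$ be the span of the elements $\Fr_1(f_{(1)})\Fr_2(Sf_{(2)})$, and let $Z=\Fr_1(\sO_\eta)\Fr_2(\sO_\eta)$. Then $\sB$ is the algebra of right coinvariants for the Hopf map $Z\to\sO_\eta$, $\Fr_1(f)\Fr_2(g)\mapsto fg$. Moreover $Z=\sB\otimes\Fr_2(\sO_\eta)$, and the kernel of this map is $\fm Z$. By (Q2), $\sA_0$ is faithfully flat over $Z$; the sign twist by the weight gradings does not affect this. Hence it is faithfully flat over $\sB$.

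Since the right $\sE$-coaction on $\sB$ is trivial, \eqref{eq:comm} gives
\begin{equation}\label{eq:central}
m\circ c=m\quad\text{on }\sB\otimes\sA_0\text{ and on }\sA_0\otimes\sB .
\end{equation}
As an algebra of $\sE$-comodules, $\sB$ is the canonical algebra $\bigoplus_\nu V_\nu\otimes V_\nu^*$ of $\cF$. By (Q1), its product differs from that of $\CC[G]$ by a $2$-cocycle on $P/Q$. Both algebras are commutative in $\cF_{\mathrm{ad}}$, so this cocycle is symmetric, hence a coboundary. The counit is an invariant point of $G$, which we may translate to the identity.

(3) By Takeuchi's theorem \cite{Ta} and (2), $M\mapsto M/\fm M$ is an equivalence from $\sB$-modules in $\sA_0$-comodules to $\sE$-comodules. Restriction corresponds to the free module functor, whose right adjoint is the forgetful functor.

(4) The algebra $\sB$ is commutative and has trivial monodromy with all $\sA_0$-comodules, so the equivalence in (3) is braided. The functors $\Phi_j$ give a braided functor $\Phi_0$ on the Deligne product $\Rep\sA_0$. The given isomorphism and evaluation define an algebra map $\Phi_0(\sB)\to\vac$. Define $\Phi_\cE(M)=\Phi_0(M)\otimes_{\Phi_0(\sB)}\vac$ on $\sB$-modules. This is a right exact braided tensor functor. It preserves monomorphisms because their duals are epimorphisms and $\Hom(T,\Phi_\cE X)=\Hom(\Phi_\cE(X^*)\otimes T,\vac)$.
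\end{proof}

\subsection{The braiding on the blow-up}

Lemma \ref{lem:glue}(1) says that $r(I,\sA)$ and $r(\sA,I)$ lie in $tR$. The next result gains one more order of vanishing. It is here that the duality $\kappa\leftrightarrow1/\kappa$ is essential.

\begin{prop}\label{prop:coiso}
We have $r(I,I)\subseteq t^2R$.
\end{prop}

\begin{proof}
For $f$ in a basis of $\sO_\eta$ homogeneous for both weight gradings, choose homogeneous lifts $f^1\in\sO_v$ of $\Fr_1(f)$ and $f^2\in\sO_{\check v}$ of $\Fr_2(f)$, with counit $\eps(f)$. Let $N$ be the $R$-span of the $f^1-f^2$, so that $I=N\sA+t\sA$.

Take basis elements $f,g$, and let $s$ be the inner product of the weights that enter the Cartan factor of $r(f,g)$. Expand \eqref{eq:theta} in PBW monomials and evaluate on $f^1,g^1$. A nontrivial monomial with all exponents less than $p$ contributes $O(t^2)$, since both of its matrix coefficients are $O(t)$. Any other nontrivial monomial has coefficient $O(t)$. By (Q1), it contributes modulo $t^2$ only if it is $F_\alpha^{(p)}\otimes E_\alpha^{(p)}$. Thus, with $\Sigma=\sum_{\alpha>0}f(E_\alpha)g(F_\alpha)$, we have modulo $t^2$
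\begin{align*}
r(f^1,g^1)&\equiv e^{\pi ip^2s/\kappa}\big(\eps(f)\eps(g)+\vartheta_p(v)\Sigma\big),\\
r(f^2,g^2)&\equiv e^{\pi iq^2s\kappa}\big(\eps(f)\eps(g)+\vartheta_q(\check v)\Sigma\big),\\
r(f^1,g^2)=r(f^2,g^1)&=e^{-\pi ipqs}\eps(f)\eps(g).
\end{align*}
Now $p^2/\kappa\equiv-pq-q^2t$ and $q^2\kappa=-pq+q^2t$. Also $\prod_{j<p}(1-\zeta^{-2j})=p$, and similarly for $\check\zeta$, so
\[
\vartheta_p(v)\equiv(-1)^{p+q}\,2\pi iq^2t,\qquad \vartheta_q(\check v)\equiv-(-1)^{p+q}\,2\pi iq^2t .
\]
All first-order terms cancel, and $r(N,N)\subseteq t^2R$.

Next, $\Delta N\subseteq N\otimes\sA+\sA\otimes N+t\sA\otimes\sA$. Bimultiplicativity of $r$ therefore gives $r(N,N\sA)\subseteq t^2R$, and so $r(N,I)\subseteq t^2R$. Finally $\Delta I\subseteq I\otimes\sA+\sA\otimes I$, and the same argument gives $r(N\sA,I)\subseteq t^2R$.
\end{proof}

The algebra $\til\sA$ is generated by $t^{-1}I$, which contains $\sA$. This is a subcoalgebra stable under the antipode, on which $\eps$ and $r$ take values in $R$. Hence $\til\sA$ is a flat coquasitriangular Hopf $R$-algebra, and $\sD=\til\sA/t\til\sA$ is coquasitriangular over $\CC$. Since $I\subseteq t\til\sA$, there is a Hopf map $\sE\to\sD$.

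\section{Tensor functors out of \texorpdfstring{$\Rep\sD$}{Rep D}}\label{sec:functors}

We now show that functors from the two quantum groups over $R$ extend to $\Rep\sD$ as soon as they can be glued at $t=0$. We then give a criterion for the extension to be an equivalence.

\subsection{Extension to the blow-up}

\begin{defi}
A \emph{realization} is a Noetherian abelian $R$-linear braided category $\cC$, with right exact tensor product and flat unit, together with exact braided tensor functors $\Phi_1:\Rep\sO_v\to\cC$ and $\Phi_2:\Rep\sO_{\check v}\to\cC$ such that:
\begin{itemize}
\item[(R1)] the monodromy on $\Phi_1X\otimes\Phi_2Y$ is $e^{-2\pi i(\lambda,\mu)}$ when $X$ and $Y$ have weights in $\lambda+Q$ and $\mu+Q$;
\item[(R2)] $\Phi_1\Fr_1\cong\Phi_2\Fr_2$ as tensor functors from $\cF$ to the category $\cC_0$ of objects killed by $t$.
\end{itemize}
\end{defi}

For example, $\Rep\til\sA$ is a realization. Fix any realization, and let $\Phi_\cE$ be as in Lemma \ref{lem:glue}(4). We pass to Ind-categories without changing notation.

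By (R1), $X\otimes Y\mapsto\Phi_1X\otimes\Phi_2Y$ is a braided tensor functor on products of flat comodules. Applying it to the left comodule $\sA$ gives an algebra $\cA$. It has a right $\sA$-coaction $\delta$ and satisfies \eqref{eq:comm}. It is flat, being a filtered colimit of rigid objects, and $\cA/t\cA=\Phi_\cE(\sA_0)$. Let $\cI\subseteq\cA$ be the preimage of $\Phi_\cE(I_0)$. This is an ideal, and $\delta(\cI)\subseteq\cI\otimes\sA+\cA\otimes I$.

\begin{lem}\label{lem:rees}
For $n\geq1$, we have $\cI^n\cap t\cA=t\cI^{n-1}$.
\end{lem}

\begin{proof}
Let $\cJ\subseteq\cI$ be the preimage of $\Phi_\cE(\fm)$. The right $\sE$-coaction on $\fm$ is trivial. So on $\cJ$ we have $\delta=\mathrm{id}\otimes1+\delta'$, where $\delta'$ maps to $\cA\otimes I$ and $(1\otimes\eps)\delta'=0$. By \eqref{eq:comm} and Proposition \ref{prop:coiso},
\begin{equation}\label{eq:commJ}
m(c-1)(\cJ\otimes\cJ)\subseteq r(I,I)\cA\subseteq t^2\cA\subseteq t\cI .
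\end{equation}

Consider the product map $\cI^{\otimes n}\to\cA/t\cI^{n-1}$. It vanishes when one factor is replaced by $t\cA$, so it factors through $\Phi_\cE(I_0^{\otimes n})$. By associativity, it factors through the image under $\Phi_\cE$ of
\[
I_0\otimes_{\sA_0}\cdots\otimes_{\sA_0}I_0=(\fm\otimes_\sB\cdots\otimes_\sB\fm)\otimes_\sB\sA_0 .
\]
By \eqref{eq:commJ}, it then factors through the image of $\Sym^n_\sB(\fm)\otimes_\sB\sA_0$. Since $\fm$ is the ideal of a point of a smooth variety, $\Sym_\sB^n(\fm)=\fm^n$. By flatness and \eqref{eq:central}, $\fm^n\otimes_\sB\sA_0=I_0^n$. Therefore the surjection $\cI^n/t\cI^{n-1}\to\Phi_\cE(I_0^n)\subseteq\cA/t\cA$ is injective.
\end{proof}

Put $F_n=t^{-n}\cI^n\subseteq\cA[t^{-1}]$, $\til\cA=\bigcup_nF_n$, and $\cB=\til\cA/t\til\cA$. Then $\cB$ is a filtered algebra in $\mathrm{Ind}\,\cC_0$. It has a filtered right $\sD$-coaction, and it satisfies \eqref{eq:comm} because $\cA[t^{-1}]$ does.

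\begin{cor}\label{cor:gr}
There is an isomorphism of Hopf algebras $\gr\sD\cong\bigoplus_nI_0^n/I_0^{n+1}$, and $\gr\cB\cong\Phi_\cE(\gr\sD)$ compatibly with coactions. The comodules of $\gr\sD$ are the comodules in $\cE$ over the symmetric coalgebra $\Sym(\fg^*)$. In particular, $\sE\subseteq\sD$, and every simple $\sD$-comodule lies in $\cE$.
\end{cor}

\begin{proof}
Iterating Lemma \ref{lem:rees} gives $F_n\cap t\til\cA=tF_{n+1}$. Hence
\[
\gr_n\cB=\cI^n/(t\cI^{n-1}+\cI^{n+1})=\Phi_\cE(I_0^n/I_0^{n+1}).
\]
The realization $\Rep\til\sA$ gives the statement about $\gr\sD$. This graded Hopf algebra has degree zero part $\sE$, so it is the smash product of $\sE$ with its right coinvariants $\bigoplus\fm^n/\fm^{n+1}=\Sym(\fg^*)$. By \eqref{eq:central}, the braiding on the coinvariants is that of $\cF_{\mathrm{ad}}$. Elements of degree one are primitive, so the coalgebra is the symmetric one. Finally, the coradical of a filtered coalgebra lies in degree zero.
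\end{proof}

\begin{thm}\label{thm:extend}
For any realization, $\Phi_\cE$ extends to an exact braided tensor functor $\Psi:\Rep\sD\to\cC_0$.
\end{thm}

\begin{proof}
Define $\Psi(X)=\cB\,\square_\sD X$, the zeroth cohomology of the cobar complex $\cB\otimes\sD^{\otimes\bullet}\otimes X$. For $X\in\cE$, this complex has an exhaustive filtration that is bounded below. By Corollary \ref{cor:gr}, the associated graded complex is the image under $\Phi_\cE$ of the cobar resolution of $X$ over $\gr\sD$. So its cohomology is $\Phi_\cE(X)$, in degree zero. Every finite-dimensional $\sD$-comodule has composition factors in $\cE$. Hence higher cohomology always vanishes, and $\Psi$ is an exact functor to $\cC_0$.

The product of $\cB$ gives associative natural maps $\Psi X\otimes\Psi Y\to\Psi(X\otimes Y)$. They are isomorphisms on $\cE$. The source is right exact and the target is exact in each variable, so they are always isomorphisms, by induction on length. They respect braidings by \eqref{eq:comm}.
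\end{proof}

\subsection{A criterion for equivalence}

We first compute some extension groups on the quantum group side.

\begin{lem}\label{lem:ext}
We have $\Ext^1_\sD(\vac,\vac)=\Ext^2_\sD(\vac,\vac)=0$. If $X,Y\in\cE$ and $X$ is projective in $\cE$, then $\Ext^j_\sD(X,Y)\cong\Hom_\cE(X,\Lambda^j\fg^*\otimes Y)$.
\end{lem}

\begin{proof}
Filtering the cobar complex gives a spectral sequence from $\Ext_{\gr\sD}(X,Y)$ to $\Ext_\sD(X,Y)$. The Koszul resolution $\Sym(\fg^*)\otimes\Lambda^\bullet\fg^*\otimes Y$ gives one from $\Ext^i_\cE(X,\Lambda^j\fg^*\otimes Y)$ to $\Ext^{i+j}_{\gr\sD}(X,Y)$. If $X$ is projective, only $i=0$ occurs. Then cohomological degree equals filtration degree, so all differentials vanish.

Now let $V\in\cF_{\mathrm{ad}}$. By Lemma \ref{lem:glue}(3) and the K\"unneth formula,
\[
\Ext^\bullet_\cE(\vac,V)=\bigoplus_\nu\Ext^\bullet_{\sO_\zeta}\big(\vac,\Fr_1(V)\otimes L(p\nu)\big)\otimes\Ext^\bullet_{\sO_{\check\zeta}}\big(\vac,\check L(q\nu)^*\big).
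\]
A nonzero term has $p\nu,q\nu\in Q$, so $\nu\in Q$. A module at $\zeta$ with weights in $pQ$ comes from $\cF$ and is semisimple, and similarly at $\check\zeta$. So neither factor has a part of degree one, and $\Ext^1_\cE(\vac,V)=0$. If $V=\vac$, a factor has a part of degree zero only when $\nu=0$, and then $\Ext^2_\cE(\vac,\vac)=0$ by (Q3). Since $\fg^*$ and $\Lambda^2\fg^*$ have no invariants, the first assertion follows.
\end{proof}

Call an object \emph{transparent} if it has trivial monodromy with every object.

\begin{thm}\label{thm:criterion}
Consider a realization with $\cC_0$ locally finite over $\CC$. Assume that the objects $\Phi_1L(\lambda)\otimes\Phi_2\check L(\mu)$, with $\mu$ $q$-restricted, are simple and exhaust the simple objects of $\cC_0$. Assume also that $\Ext^1_{\cC_0}(\vac,\vac)=0$. Then $\Psi$ is an equivalence, and all transparent objects are direct sums of copies of $\vac$.
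\end{thm}

\begin{proof}
\emph{Simple objects.} If $X\neq0$, then $\vac$ embeds in $X\otimes X^*$, so $\Psi X\neq0$. Thus the $\sD$-comodules $L(\lambda)\otimes\check L(\mu)$ with $\mu$ restricted are simple. Every simple $\sE$-comodule is a composition factor of an $\sA_0$-comodule, and $\check L(q\nu)\cong L(p\nu)$ in $\cE$. So by (Q2) and Corollary \ref{cor:gr}, there are no other simple $\sD$-comodules.

\emph{Transparent objects.} Let $f_x\in\sA$ be the highest weight matrix coefficient of the Weyl module of highest weight $x\in P_+\times P_+$. The bilinear form $\mathsf Q$ that gives the monodromy satisfies $\mathsf Q(f_x,f_{x'})=e^{2\pi i\langle x,x'\rangle}$. For $\nu\in P_+$, the element
\[
d_\nu=t^{-1}\big(f_{(p\nu,0)}-f_{(0,q\nu)}\big)
\]
lies in $\til\sA$ and has counit zero. If $x=(\lambda,\mu)$, then $\langle(p\nu,-q\nu),x\rangle=qt\kappa^{-1}(\nu,\lambda-\kappa\mu)$. So with $\xi=q\lambda+p\mu$,
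\[
\mathsf Q(d_\nu,f_x)\equiv2\pi i\kappa_0^{-1}(\nu,\xi)\,e^{-2\pi i(\nu,\xi)}\pmod t .
\]
Taking $\nu=\xi$ shows that no simple $\sD$-comodule other than $\vac$ is transparent. By Lemma \ref{lem:ext}, every transparent object of $\Rep\sD$ is a sum of copies of $\vac$.

For $Y$ rigid, let $\mathsf m_{Y,X}:X\to Y^*\otimes Y\otimes X$ be adjoint to $c^2-1$. This is natural in $X$ and vanishes for $X=\vac$. For $X\in\Rep\sD$, let $X^{\vac}$ be the sum of its trivial subobjects. By the last paragraph and finite length, we can choose $Y\in\Rep\sD$ with
\begin{equation}\label{eq:kernel}
\ker\mathsf m_{Y,X}=X^\vac .
\end{equation}

\emph{Full faithfulness.} Any morphism $\vac\to\Psi X$ lands in $\ker\mathsf m_{\Psi Y,\Psi X}=\Psi(X^\vac)$. Hence $\Hom(\vac,\Psi X)=\Hom(\vac,X)$, and $\Psi$ is fully faithful by rigidity. Every simple subobject of $\Psi X$ therefore comes from a subobject of $X$. By induction on length, the essential image is closed under subquotients.

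\emph{Extensions.} Consider an exact sequence $0\to\Psi X\to M\to\vac\to0$ in $\cC_0$, and first suppose $X^\vac=0$. Choose $Y$ as in \eqref{eq:kernel}. Since $\mathsf m_{\Psi Y,\vac}=0$, the map $\mathsf m_{\Psi Y,M}$ takes values in $\Psi(Y^*\otimes Y\otimes X)$. It is injective on $\Psi X$. Thus $M$ embeds in $\Psi(Y^*\otimes Y\otimes X)\oplus\vac$, and lies in the image of $\Psi$.

In general, $X/X^\vac$ has no trivial subobject, by Lemma \ref{lem:ext}. So the class of $M/\Psi(X^\vac)$ comes from $\Ext^1_\sD(\vac,X/X^\vac)$. It lifts to some $e\in\Ext^1_\sD(\vac,X)$, because $\Ext^2_\sD(\vac,X^\vac)=0$. Then $[M]-\Psi(e)$ comes from $\Ext^1_{\cC_0}(\vac,\Psi(X^\vac))=0$. Hence $\Psi$ is surjective on $\Ext^1(\vac,X)$. Tensoring with duals shows that it is surjective on every $\Ext^1(X',X)$. Essential surjectivity follows by induction on length.
\end{proof}

\section{Deforming the Kazhdan-Lusztig equivalence}\label{sec:deform}

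To obtain a realization from the $W$-algebra, we need vertex tensor categories and the affine equivalence over $R$.

\subsection{Vertex tensor categories over \texorpdfstring{$R$}{R}}\label{subsec:overR}

Let $V$ be the affine vertex algebra or the $W$-algebra over $R$ at shifted level $\kappa$. Then $V/t^nV$ is a grading-restricted M\"obius vertex algebra over $\CC$. By Huang's theorem \cite{Hu}, which extends \cite{HLZ}, its $C_1$-cofinite grading-restricted generalized modules form a braided monoidal category. The tensor product $\tens$ is right exact, and $e^{2\pi iL(0)}$ is a twist. We will also use that the image of an intertwining operator on $C_1$-cofinite modules $M,N$ is $C_1$-cofinite, and that
\begin{equation}\label{eq:nahm}
\dim(M\tens N)/C_1\leq\dim(M/C_1)\,\dim(N/C_1);
\end{equation}
see \cite{Mi} and \cite[Proposition 3.6]{MS}.

Intertwining operators are $R$-bilinear, since $t$ is a vector of weight zero. By the universal property of $\tens$, reduction modulo $t^{n-1}$ is a braided tensor functor; compare \cite[\S2.4]{MY}. Let $\cM(V)$ be the inverse limit of these categories. Its objects are graded $V$-modules whose homogeneous spaces are finite over $R$.

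Suppose that a Serre subcategory of finite-length $V/tV$-modules consists of $C_1$-cofinite modules and is closed under $\tens$. Then the objects $M$ of $\cM(V)$ with $M/tM$ in this subcategory form a Noetherian abelian monoidal category. Indeed, $\bigoplus t^nM/t^{n+1}M$ is a quotient of $(M/tM)[t]$, so the usual Artin-Rees argument applies.

For the affine vertex algebra at negative level, all $C_1$-cofinite modules have finite length. Thus $\cK=\cM(V)$ is Noetherian abelian, with $\cK_0=KL^k(\fg)$.

\begin{lem}\label{lem:rigid}
Assume \textup{(KL)}. Then flat objects of $\cK$ are rigid, and tensor products of flat objects are flat.
\end{lem}

\begin{proof}
Work modulo $t^n$, with $X$ free over $R/t^n$. The unit is self-contragredient, since it is simple modulo $t$. So the category has internal Homs, and $\underline{\Hom}(X,\vac)$ is the contragredient $X'$ \cite{ALSW}. We must show that $X'\tens Y\to\underline{\Hom}(X,Y)$ is always an isomorphism. If $tY=0$, this is the corresponding map for $X_0$, because $X'/tX'=(X_0)'$; and $X_0$ is rigid by (KL). The source is right exact and the target is left exact in $Y$, so the general case follows by induction on length. Tensoring with a rigid object is exact, which gives the last assertion.
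\end{proof}

If $X,Y\in\cK$ are flat and $\Ext^1_{\cK_0}(X_0,Y_0)=0$, then morphisms lift one order at a time. Thus $\Hom(X,Y)$ is free, with reduction $\Hom(X_0,Y_0)$. We use this repeatedly below, together with (Q3).

\subsection{Lifting the equivalence}\label{subsec:lift}

\begin{thm}\label{thm:lift}
The equivalence $\cK_0\cong\Rep\sO_\zeta$ of \textup{(KL)} lifts to an $R$-linear braided tensor equivalence $\cK\cong\Rep\sO_v$ which matches Weyl modules. The same holds at the dual level.
\end{thm}

\begin{proof}
Let $\Delta_a\in\cK$ be the Weyl module of highest weight $a$, and let $\bar\Delta_b$ be the one whose quantum reduction has lowest weight $-b$. Assign them degrees $a$ and $-b$. On their tensor products, let $\bar c$ be the braiding divided by the value of $\phi$ on the degrees. Write $\omega_i$ for the fundamental weights.

\emph{Step 1: structure maps.} The module $\Hom(\Delta_{a_1+\cdots+a_n},\Delta_{a_1}\tens\cdots\tens\Delta_{a_n})$ is free of rank one. The balancing equation shows that $\bar c^{\,2}=1$ on these lines. On the line for $(\omega_i,\omega_i)$ we have $\bar c=1$, since this holds modulo $t$. So $\bar c$ canonically identifies the lines for all orderings of a list of fundamental weights. Choosing one generator for each list gives maps
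\[
T_{a,a'}:\Delta_{a+a'}\to\Delta_a\tens\Delta_{a'}
\]
which are coassociative, are cocommutative for $\bar c$, and lift the standard maps on highest weight vectors. In the same way we get maps $T$ for the $\bar\Delta_b$, normalized on lowest weight vectors.

Lift the standard pairings to $S_b:\bar\Delta_b\tens\Delta_b\to\vac$. The composite $S_b(1\tens S_{b'}\tens1)(T_{b,b'}\tens T_{b',b})$ is a multiple of $S_{b+b'}$. The multiples form a $2$-cocycle on $P_+$ with values in $1+tR$, which is symmetric by cocommutativity. After rescaling the $S_b$, we may assume it is trivial.

\emph{Step 2: a fiber functor.} Put $M_{b,a}=\bar\Delta_b\tens\Delta_a$. The maps $(1\tens S_e\tens1)(T_{b,e}\tens T_{e,a}):M_{b+e,a+e}\to M_{b,a}$ form an inverse system. Define
\[
\omega(X)=\bigoplus_{\lambda\in P}\ \varinjlim_{a-b=\lambda}\Hom(M_{b,a},X).
\]
For $X\in\cK_0$ and $b$ large, $\Ext^1(M_{b,a},X)=0$ by (Q3). Also, evaluation on the lowest $\otimes$ highest weight vector identifies $\Hom(M_{b,a},X)$ with the $(a-b)$-weight space of $X$ \cite[Chapter 23]{Lu}. Hence the limits stabilize for all $X\in\cK$, and $\omega$ is an exact functor lifting the forgetful functor.

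Applying $T\tens T$, and then $\bar c^{\,-1}$ to the two middle factors, gives coassociative maps
\[
M_{b+b',a+a'}\to M_{b,a}\tens M_{b',a'}.
\]
They respect the inverse systems, by cocommutativity and because $\bar c$ is natural for the degree zero maps $S_e$. The resulting maps $\omega(X)\otimes\omega(Y)\to\omega(X\tens Y)$ are the standard ones modulo $t$. So they are isomorphisms for flat objects, and then in general by right exactness.

\emph{Step 3: the braiding is triangular.} Identity maps define vectors $x_a\in\omega(\Delta_a)$ and $\bar x_b\in\omega(\bar\Delta_b)$. The vector represented by $f:M_{b,a}\to X$ is $\omega(f)(\bar x_b\otimes x_a)$. The hexagon axiom and cocommutativity of $T$ give, for every weight vector $y$,
\begin{equation}\label{eq:extremal}
c(x_a\otimes y)=\phi(x_a,y)\,y\otimes x_a,\qquad c(y\otimes\bar x_b)=\phi(y,\bar x_b)\,\bar x_b\otimes y .
\end{equation}
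We claim that $c(x\otimes y)$ is $\phi(x,y)\,y\otimes x$ plus terms in which the weight of $x$ is raised. By naturality and \eqref{eq:extremal}, it suffices to take $x=\bar x_b$. Then the weight cannot be lowered. The coefficient of $\bar x_b$ is determined by \eqref{eq:extremal} and naturality with respect to $S_b$, and is as claimed.

\emph{Step 4: Chevalley generators.} We use the following principle, over $R$ and modulo $t$. Let $u$ be a natural endomorphism of $\omega$ on flat objects, with coproduct $u\otimes K+K'\otimes u$ for weight characters $K,K'$. If $u$ kills all $x_{\omega_j}$ and $\bar x_{\omega_j}$, then $u=0$. Indeed, the injective maps $\omega(T)$ show that $u$ kills all $\bar x_b\otimes x_a$.

Let $y_i\in\omega(\Delta_{\omega_i})$ and $\bar y_i\in\omega(\bar\Delta_{\omega_i})$ be weight vectors lifting $F_ix_{\omega_i}$ and $E_i\bar x_{\omega_i}$. By Step 3, there are operators $F_i',E_i'$ with
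\[
c(y_i\otimes y)=\phi(y_i,y)\big(y\otimes y_i+F_i'y\otimes x_{\omega_i}\big),\qquad
c(x\otimes\bar y_i)=\phi(x,\bar y_i)\big(\bar y_i\otimes x+\bar x_{\omega_i}\otimes E_i'x\big).
\]
By the hexagon axioms, they have the coproducts of $F_i$ and $E_i$, where $K_i=\phi(\alpha_i,\cdot)^{-1}$.

On the span of $x_{\omega_i}\otimes y_i$ and $y_i\otimes x_{\omega_i}$, the braiding has the eigenvalue $\phi(\omega_i,\omega_i)$, coming from the image of $T$. This forces $F_i'x_{\omega_i}=(v^{-1}-v)y_i$. Put $F_i=F_i'/(v^{-1}-v)$. This is defined over $R$: the denominator is a unit unless $p=1$, and then it has valuation one and $F_i'\equiv0\pmod t$. By the principle, $F_i$ reduces to the standard operator.

Computing $c(y_i\otimes\bar y_i)$ from both formulas shows that $E_i'y_i$ is $(v^{-1}-v)x_{\omega_i}$ times a unit. So we can likewise rescale $E_i'$ to an operator $E_i$ with $E_iy_i=x_{\omega_i}$. Consider
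\[
[E_i,F_j]-\delta_{ij}\frac{K_i-K_i^{-1}}{v-v^{-1}} .
\]
It kills all $x_{\omega_l}$. It also kills all $\bar x_{\omega_l}$, by weights if $i\neq j$ and by naturality for $S_{\omega_l}$ if $i=j$. So it vanishes by the principle. This relation fixes the reduction of $E_i\bar x_{\omega_i}$, so $E_i$ also reduces to the standard operator.

After inverting $t$, the Serre relations hold automatically in finite-dimensional weight modules. If $p>1$, then $E_i^p\equiv0\pmod t$ and $[p]_v!$ has valuation one. So $E_i^{(p)}$, and hence every divided power, preserves $\omega(X)$. The reduction of $E_i^{(p)}$ is the standard operator: their difference is skew-primitive, and it kills all $x_{\omega_j}$ and $\bar x_{\omega_j}$ by weights. The same holds for $F_i$. If $p=1$, the quantum factorials are units.

\emph{Step 5: conclusion.} Passing to quotients of flat objects, we obtain an exact tensor functor $\omega:\cK\to\Rep\sO_v$ lifting the given equivalence. By Nakayama's lemma, it sends $\Delta_a$ to the quantum Weyl module. On both sides, every object has a presentation by sums of the $M_{b,a}$ with $b$ arbitrarily large. For such $b$,
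\[
\Hom(M_{b,a},X)=\omega(X)_{a-b}=\Hom(\omega(M_{b,a}),\omega(X)).
\]
So $\omega$ is an equivalence. By \eqref{eq:extremal}, the two braidings agree on $x_a\otimes\bar x_b$, which generates $\omega(\Delta_a)\otimes\omega(\bar\Delta_b)$ after inverting $t$. They therefore agree on all flat objects, and hence everywhere.
\end{proof}

\section{The two Drinfeld-Sokolov reductions}\label{sec:DS}

In this section we construct the functors $\Phi_1$ and $\Phi_2$ and prove (R1). We assume (KL) throughout.

\subsection{The BRST complex}

Let $C(X)=X\otimes\Lambda$ be the BRST complex, where $\Lambda$ is the ghost vertex superalgebra, and let $H(X)$ be its zeroth cohomology. The differential depends on the functional $\chi$ that is $1$ on the simple root vectors and zero on $\fh$ and the other root spaces. Let $\cW=H(\vac)$, and put $\cM=\cM(\cW)$. The \emph{height} of a vector is its $\rho$-eigenvalue. The $\cW$-conformal weight is the usual conformal weight minus the height. We use the following facts.
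\begin{itemize}
\item[(D1)] \cite{FG,Ar2}. All other cohomology groups vanish on $\cK_0$. Hence $H$ is exact on $\cK$.
\item[(D2)] \cite[Chapter 15]{FB}, \cite{AF}. The ghost-corrected currents $\hat a$, $a\in\fb_-$, generate an affine vertex algebra containing $\cW$. The module $H(\Delta_\lambda)$ embeds in the module for this algebra induced from $V_\lambda$. Each weight vector $x\in V_\lambda$ extends to a cocycle $w_x$, equal to $x$ plus terms of greater height, all of which are descendants under the $\hat a(-n)$, $n\geq1$. The PBW monomials in the creation modes of the generators of $\cW$, applied to the $w_x$ for $x$ in a basis, form a basis of $H(\Delta_\lambda)$.
\item[(D3)] \cite{FF,AFO,Ar1}. The projection $\fb_-\to\fh$ embeds $\cW$ in the Heisenberg vertex algebra $\FF_0$ of level $\kappa$, also modulo $t$. The $W$-algebras at $\kappa$ and $1/\kappa$ have the same image when the Fock module of weight $\mu$ for the latter is identified with $\FF_{-\kappa\mu}$. The Fock module $\FF_a$ has $\cW$-highest weight given by the orbit of $a+\rho-\kappa\rho$, and lowest conformal weight $h(a)=(a,a+2\rho-2\kappa\rho)/2\kappa$.
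\item[(D4)] \cite[Main Theorem 2]{Ar1}. Suppose a non-critical weight is non-integral on every root $-\beta+n\delta$ with $\beta>0$ and $1\leq n\leq\mathrm{ht}\,\beta$. Then the reduction of the corresponding irreducible module is irreducible. For $q\geq h$, this gives $H(L(\lambda))\cong\bL_{\lambda,0}$ for all $\lambda\in P_+$.
\end{itemize}
The duality in (D3) holds over $R$ because both images are saturated in $\FF_0$ and agree at generic level. By (D2), the projection $V_\lambda\to V_\lambda/\mathfrak n_-V_\lambda$ induces a $\cW$-module map
\begin{equation}\label{eq:miura}
H(\Delta_\lambda)\longrightarrow\FF_\lambda
\end{equation}
which matches the highest weight vectors. By (D1) and (D2), $H$ takes values in $\cM$.

\subsection{Reduction is a tensor functor}

\begin{thm}\label{thm:DS}
The functor $H:\cK\to\cM$ is a braided tensor functor.
\end{thm}

\begin{proof}
\emph{The lax structure.} We follow \cite[\S5]{AL}, working modulo $t^n$. For an intertwining operator $\cY$, the operator $\cY_C=\cY\otimes Y_\Lambda$ is compatible with the differential. It therefore induces an intertwining operator on cohomology. This gives natural maps $J:H(X)\tens H(Y)\to H(X\tens Y)$, which respect units and skew-symmetry.

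The operators $\cY_C$ preserve $\fh$-weights. On each $\fh$-weight space, the two conformal gradings differ by a constant and have finite-dimensional pieces. So, in each $\cW$-conformal weight, a product or iterate evaluated on cocycles is a convergent series of cocycles in a fixed finite-dimensional space. Its class is the sum of the classes of its terms. Thus $J$ respects associativity as well as braiding.

\emph{Reduction to Weyl modules.} If $J$ is an isomorphism modulo $t$, then it is one for flat $X,Y$, by Nakayama's lemma and flatness of the target. It is then one in general, by right exactness. So set $t=0$. The source of $J$ is right exact and the target is exact. Every object has a presentation by modules with Weyl filtrations, so we may take $X=\Delta_\lambda$ and $Y=\Delta_\mu$. By (KL), $X\tens Y$ has a Weyl filtration with the multiplicities of $V_\lambda\otimes V_\mu$.

\emph{Whittaker coinvariants.} For any $Z$ with a Weyl filtration, let $Z_\chi$ be its quotient by the images of $a(-n)+\delta_{n,1}\chi(a)$, for $a\in\fg$ and $n\geq1$. This is exact in $Z$, is graded by $\cW$-conformal weight, and equals $V_\lambda$ for $Z=\Delta_\lambda$. Define $\sigma:C(Z)\to Z_\chi$ by taking the coefficient of the ghost vacuum.

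The map $\sigma$ kills coboundaries. Indeed, the only terms of the differential that can produce the ghost vacuum are those containing $e_\alpha(-n)+\delta_{n,1}\chi(e_\alpha)$ with $n\geq1$. It also kills the image of $\hat a(-n)$ for $a\in\fb_-$ and $n\geq1$, and hence it kills $C_1(H(Z))$. For Weyl modules, $\sigma(w_x)=x$. By (D2) and induction on the filtration,
\begin{equation}\label{eq:free}
\sigma:H(Z)/C_1\xrightarrow{\ \sim\ }Z_\chi,\qquad \ch H(Z)=\ch\cW\cdot\ch(H(Z)/C_1).
\end{equation}

\emph{Surjectivity.} Let $Z=X\tens Y$, with universal intertwining operator $\cY$. Put $\beta(w\otimes w')=\sigma(\cY_C(w,1)w')$, which is a finite sum. The space $\beta(X\otimes Y)$ is stable under the grading operator of $Z_\chi$, by the $L(0)$-bracket formula. It therefore contains the images of all coefficients of $\cY$, and equals $Z_\chi$.

The Ward identities for rational functions vanishing at infinity move a negative current mode on one factor to non-negative modes on the other, plus a scalar term coming from $\chi$. Hence $\beta(V_\lambda\otimes V_\mu)=Z_\chi$. For the currents $\hat a$, $a\in\fb_-$, there is no scalar term, so these identities preserve total height. By (D2),
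\[
\beta(w_x\otimes w_y)=\beta(x\otimes y+\text{elements of }V_\lambda\otimes V_\mu\text{ of greater height}).
\]
So the vectors $\beta(w_x\otimes w_y)$ also span $Z_\chi$. By \eqref{eq:free}, the image of $J$ maps onto $H(Z)/C_1$. Thus $J$ is surjective.

\emph{Injectivity.} Let $M=H(X)\tens H(Y)$. By \eqref{eq:nahm}, $\dim M/C_1\leq\dim V_\lambda\dim V_\mu=\dim Z_\chi$. So $J$ induces a graded isomorphism of $C_1$-quotients. The module $M$ is spanned by PBW monomials applied to a complement of $C_1(M)$. Thus $\ch M\leq\ch H(Z)$ by \eqref{eq:free}, and $J$ is injective.
\end{proof}

Combining Theorems \ref{thm:lift} and \ref{thm:DS} at $\kappa$ and $1/\kappa$, and using (D3), we obtain exact braided tensor functors
\[
\Phi_1:\Rep\sO_v\to\cM,\qquad\Phi_2:\Rep\sO_{\check v}\to\cM .
\]

\subsection{Monodromy between the two reductions}

Write $\check\Delta_\mu$ for the Weyl modules at the dual level. Composing the maps \eqref{eq:miura} with a Heisenberg intertwining operator gives a module map
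\begin{equation}\label{eq:fock}
\Phi_1\Delta_\lambda\tens\Phi_2\check\Delta_\mu\longrightarrow\FF_{\lambda-\kappa\mu}
\end{equation}
whose image contains the highest weight vector.

\begin{prop}\label{prop:R1}
The functors $\Phi_1$ and $\Phi_2$ satisfy \textup{(R1)}.
\end{prop}

\begin{proof}
We may assume that $X$ and $Y$ are flat. By rigidity,
\[
\End(\Phi_1X\tens\Phi_2Y)=\Hom\big(\Phi_1(X^*\otimes X),\Phi_2(Y\otimes Y^*)\big).
\]
This is torsion-free, so we may invert $t$. Then both quantum group categories are semisimple, and we may take $X=\Delta_\lambda$ and $Y=\check\Delta_\mu$.

The twist acts on $\Phi_1\Delta_{\lambda'}$ by $e^{2\pi ih(\lambda')}$ and on $\Phi_2\check\Delta_{\mu'}$ by $e^{2\pi ih(-\kappa\mu')}$. The $t$-derivatives of $h(\lambda')$ and $h(-\kappa\mu')$ at zero are
\[
-(\lambda',\lambda'+2\rho)/2\kappa_0^2\qquad\text{and}\qquad(\mu',\mu'+2\rho)/2 .
\]
These differ unless $\lambda'=\mu'=0$. So only the trivial summands contribute to the endomorphism space above, which is one-dimensional. The monodromy is therefore a scalar. By \eqref{eq:fock} and the balancing equation, it equals
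\[
e^{2\pi i(h(\lambda-\kappa\mu)-h(\lambda)-h(-\kappa\mu))}=e^{-2\pi i(\lambda,\mu)}.\qedhere
\]
\end{proof}

\section{The correspondence}\label{sec:proof}

We now assume $q\geq h$ and (KL). Until Section \ref{subsec:end} we set $t=0$, and we work among $C_1$-cofinite modules, without assuming that they form an abelian category.

\subsection{The Frobenius modules}

\begin{prop}\label{prop:R2}
The tensor functors $\Phi_1\Fr_1$ and $\Phi_2\Fr_2$ are isomorphic.
\end{prop}

\begin{proof}
Let $X$ be a module at $\zeta$ with weight multiplicities $m(\beta)$. By (D1), (D2), and Weyl's character formula,
\[
\ch\Phi_1X=\gamma(z)\sum_{\beta}\sum_{w}m(\beta)\det(w)\,z^{|\beta+w\rho-\kappa_0\rho|^2/2\kappa_0},
\]
where $w$ runs over the Weyl group and $\gamma(z)$ is independent of $X$. Applying this at the dual level and using Weyl invariance gives the same formula for $\Phi_2$, with $\beta$ replaced by $-\kappa_0\beta$ in the exponent. The factor $\gamma$ is the same, as one sees from the unit object. Since $-\kappa_0q=p$, the modules $\Phi_1L(p\nu)$ and $\Phi_2\check L(q\nu)$ have the same character.

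The first is $\bL_{p\nu,0}$, by (D4). The lowest conformal weight space of the second is the image of that of $\Phi_2\check\Delta_{q\nu}$. By \eqref{eq:miura}, it has the highest weight of $\bL_{0,q\nu}=\bL_{p\nu,0}$. So the second module has the first as a subquotient, and they are isomorphic.

Thus both functors are fully faithful on $\cF$, with the same image. They differ by a braided autoequivalence of $\cF$ that fixes all objects. Such an autoequivalence is given by a natural automorphism of the tensor product, subject to the cocycle identity and to commutation with the braiding. These conditions are unaffected by the scalars in (Q1). It therefore defines a symmetric autoequivalence of $\Rep G$ fixing all objects. This comes from an inner automorphism of $G$, and so is trivial.
\end{proof}

\subsection{Simple modules}

\begin{lem}\label{lem:simple}
If $\mu$ is $q$-restricted, then $\Phi_2\check L(\mu)\tens\Phi_1L(\lambda)$ is simple.
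\end{lem}

\begin{proof}
Put $X=\check L(\mu)$ and $N=\Phi_1L(\lambda)$; the latter is simple by (D4). For $Y\in\Rep\sO_{\check\zeta}$, monodromy followed by evaluation gives a map $Y^*\otimes Y\otimes X\to X$, and hence a morphism $Y^*\otimes Y\to X\otimes X^*=\End(X)$. Let $A$ be the algebra generated by the images of these morphisms. It is stable under the adjoint action.

Highest weight vectors of Weyl modules show that $A$ contains the invertible operators $k_i$ acting on weight $\beta$ by $\check\zeta^{-2(\omega_i,\beta)}$. Applying $\mathrm{ad}\,E_i$ and $\mathrm{ad}\,F_i$ to $k_i$, and using $\check\zeta^2\neq1$, we get $E_i,F_iK_i\in A$. By (Q2), the only vectors killed by all $E_i$ are the highest weight vectors, and these generate $X$ under the $F_iK_i$. So $X$ is a simple $A$-module, and $A=\End(X)$ by Burnside's theorem.

Monodromy also gives maps $\Phi_2(Y^*\otimes Y)\tens M\to M$, natural in all $C_1$-cofinite modules $M$. Take $Y$ with weights in one coset of $Q$, and $M=\Phi_2X\tens N$. By (R1), this map is a nonzero scalar multiple of the action on the first factor. Composites of these maps descend to every quotient $M'$ of $M$. Hence, by right exactness, $M'$ is a quotient of $M$ as a module over the algebra $\Phi_2(A)$.

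Now $X^*\otimes_AX\cong\vac$ and $X\otimes X^*=A$. Therefore $M'\cong\Phi_2X\tens N'$, where $N'=\Phi_2X^*\tens_{\Phi_2(A)}M'$ is a quotient of $N$. So $M'$ is $0$ or $M$. The same identities show that $M\neq0$.
\end{proof}

\begin{prop}\label{prop:kac}
If $\mu$ is $q$-restricted, then $\Phi_1L(\lambda)\tens\Phi_2\check L(\mu)\cong\bL_{\lambda,\mu}$. These modules exhaust the Kac table without repetition. The category $\cO^k$ consists of $C_1$-cofinite modules and is closed under $\tens$.
\end{prop}

\begin{proof}
Each $\xi$ in $\Xi=qP_++pP_+$ is uniquely $q\lambda+p\mu$ with $\lambda\in P_+$ and $\mu$ $q$-restricted. Let $\Sigma_\xi$ be the corresponding simple module of Lemma \ref{lem:simple}. The module $\bL_{\lambda,\mu}$ depends only on $\xi$; denote it by $\bL_\xi$. These are pairwise non-isomorphic, because $\xi+(p+q)\rho$ is dominant.

By (Q2) and Proposition \ref{prop:R2}, for $\mu$ restricted we have
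\[
\Phi_1L(\lambda)\tens\Phi_2\check L(\mu+q\nu)\cong\Phi_1\big(L(\lambda)\otimes L(p\nu)\big)\tens\Phi_2\check L(\mu).
\]
By right exactness, every $\Phi_1X\tens\Phi_2Y$ thus has finite length, with composition factors among the $\Sigma_{\xi'}$. For $X=\Delta_\lambda$ and $Y=\check\Delta_\mu$, these satisfy $\xi'\leq\xi$ in the dominance order. By \eqref{eq:fock}, $\bL_\xi$ is one of them. So $\bL_\xi\cong\Sigma_{s(\xi)}$ for an injective map $s:\Xi\to\Xi$ with $s(\xi)\leq\xi$. Only finitely many elements of $\Xi$ lie below a given one, so $s$ is the identity.

Extensions of $C_1$-cofinite modules are $C_1$-cofinite. A product of two simple objects of $\cO^k$ has the form $\Phi_1X\tens\Phi_2Y$, and so lies in $\cO^k$. Closure under $\tens$ follows by right exactness.
\end{proof}

\subsection{Proofs of the main results}\label{subsec:end}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\cC\subseteq\cM$ consist of the objects whose reduction lies in $\cO^k$. By Proposition \ref{prop:kac} and Section \ref{subsec:overR}, it is a Noetherian abelian braided category with $\cC_0=\cO^k$. It contains the images of $\Phi_1$ and $\Phi_2$. It is a realization by Propositions \ref{prop:R1} and \ref{prop:R2}, so Theorem \ref{thm:extend} provides $\Psi$.

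The hypothesis on simple objects in Theorem \ref{thm:criterion} is Proposition \ref{prop:kac}. It remains to show that any self-extension of $W^k(\fg)$ splits. Such an extension has no vectors of conformal weight one. So every vector of generalized weight zero is killed by $L(-1)$, and is the image of the vacuum under a module map from $W^k(\fg)$. A lift of the vacuum therefore splits the extension.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Part (1) follows from Theorems \ref{thm:main} and \ref{thm:criterion}. For (2), $\cE$ is a full subcategory of $\Rep\sD$ by Corollary \ref{cor:gr}. If $X$ is a comodule for either factor of $\sA_0$, then Lemma \ref{lem:glue}(3) gives
\[
\Hom_\cE(\vac,X)=\Hom_{\sA_0}(\vac,X\otimes\sB)=\Hom(\vac,X).
\]
Full faithfulness follows by rigidity.

For (3), combine Proposition \ref{prop:kac} with the grading of $\sE$-comodules by $\xi=q\lambda+p\mu$. The characters of the simple objects have distinct highest weights, so they are linearly independent. By (Q2), the statement is unchanged if the roles of $p$ and $q$ are exchanged.

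For (4), the comodule $L((p-1)\rho)\otimes\check L((q-1)\rho)$ is projective in $\Rep\sA_0$ by (Q2). It remains projective in $\cE$ by Lemma \ref{lem:glue}(3). Its tensor product with $V_\nu\in\cF$ is simple and projective in $\cE$, and corresponds to $\mathbf S_\nu$. Now apply Lemma \ref{lem:ext} and $\fg^*\cong\fg$.
\end{proof}

\end{document}
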